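\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\dv}{\operatorname{div}}

\title[Prescribed Gauss-Kronecker curvature without convexity]{The prescribed Gauss-Kronecker curvature problem for closed hypersurfaces without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
\noindent
The Gauss-Kronecker curvature of a closed hypersurface can be prescribed in several ways. In the Minkowski problem it is a function of the unit normal (see S.Y. Cheng and S.T. Yau [CY]), and in the work of V.I. Oliker [O] it is a function of the position. H. Gluck [G] prescribed it on the abstract manifold, and proved that every strictly positive function on $S^n$, $n\ge2$, is the curvature of an embedding in $\R^{n+1}$. All these solutions are convex. Z. Wang [W] posed the problem for graphs over a product of spheres inside the unit sphere. He showed that no closed strictly convex solution exists there, and solved a Dirichlet problem on subdomains instead.

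Two neighboring problems have complete answers for curvature of either sign. B. Dahlberg [D] characterized the curvature functions of simple closed plane curves. J. Kazdan and F. Warner [KW] showed that the sign condition given by the Gauss-Bonnet theorem characterizes the curvature functions of abstract metrics on a closed surface. This paper gives the corresponding answer for surfaces in $\R^3$ and for several classes of hypersurfaces.

Let $M$ be a closed connected manifold of dimension $n\ge 2$. For an immersion $f$ of $M$ in an $(n+1)$-dimensional space form, with a unit normal, write $g$ and $\II$ for the fundamental forms and $K_f=\det\II/\det g$. For embeddings in $\R^{n+1}$ we use the inner normal. The main problem is: given $K\in C^\infty(M)$, is there a smooth embedding $f$ with $K_f=K$?

\begin{thm}\label{T1}
Let $M$ be a closed connected orientable surface and $K\in C^\infty(M)$.

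\noindent (i) If $M$ is a sphere, $K$ is the Gauss curvature of a smooth embedding of $M$ in $\R^3$ if and only if $K$ is positive somewhere.

\noindent (ii) If $M$ has positive genus, $K$ is the Gauss curvature of a smooth embedding of $M$ in $\R^3$ if and only if $K$ changes sign.
\end{thm}

Nothing is assumed about the zeros or the critical points of $K$. To our knowledge, the theorem is new in every positive genus, and on the sphere for general $K$ that are not strictly positive. It is the case $n=2$ of the following result, whose first part removes the positivity from Gluck's theorem for smooth functions.

\begin{thm}\label{T2}
Let $n\geq2$.

\noindent (i) A smooth function on $S^n$ is the Gauss-Kronecker curvature of a smooth embedding in $\R^{n+1}$ if and only if it is positive somewhere.

\noindent (ii) On a connected sum of one or more copies of $S^1\times S^{n-1}$, every smooth function that changes sign is the Gauss-Kronecker curvature of a smooth embedding in $\R^{n+1}$. For even $n$ the change of sign is necessary.
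\end{thm}

The graphs considered in [W] are
\begin{equation}\label{graph}
X_u:S^m\times S^l\to S^{m+l+1},\qquad (a,b)\mapsto \frac{a}{(1+e^{-2u})^{1/2}}+\frac{b}{(1+e^{2u})^{1/2}} .
\end{equation}
With the normal chosen in [W], a constant $u$ gives principal curvatures $-e^{-u}$ along $S^m$ and $e^u$ along $S^l$. We obtain closed solutions when one factor is a circle.

\begin{thm}\label{T3}
Let $K\in C^\infty(S^1\times S^l)$. If $l\ge2$, assume that $K$ is negative somewhere. If $l=1$, assume that $K+1$ changes sign or vanishes identically. Then there are a smooth function $u$ and a diffeomorphism $\varphi$ of $S^1\times S^l$ such that $X_u\circ\varphi$ has Gauss-Kronecker curvature $K$. For $l=1$ the assumption is necessary, even for immersions.
\end{thm}

Here, as in [G] and [KW] but not in [W], the parametrization is one of the unknowns. Products with $m,l\ge2$ are not covered. All three theorems follow from one existence result for the following class.

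\begin{dfn}\label{LC}
An immersion is \textbf{leafwise convex} if there is a smooth map $h:M\to\R/\Z$ such that $\II$ is positive definite on $\ker dh_z$ for every $z\in M$.
\end{dfn}

At a critical point of $h$ this means that $\II$ is positive definite. By compactness, the condition is open under $C^1$ changes of $h$ and $C^2$ changes of the immersion.

\begin{thm}\label{T4}
Let $f_0$ be a leafwise convex immersion of $M$ in $\R^{n+1}$, $S^{n+1}$ or $\mathbb H^{n+1}$. Let $K\in C^\infty(M)$ satisfy
\begin{equation}\label{range}
\min K<K_{f_0}<\max K\qquad\text{on } M.
\end{equation}
Then there are smooth immersions $f$, arbitrarily $C^1$-close to $f_0$, and diffeomorphisms $\varphi$ of $M$ such that $K_f=K\circ\varphi$.
\end{thm}

Thus $f\circ\varphi^{-1}$ has curvature $K$, and it is an embedding if $f_0$ is one and $f$ is close enough to $f_0$.

\begin{proof}[Proof of Theorems \ref{T1}--\ref{T3} from Theorem \ref{T4}]
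A closed hypersurface of $\R^{n+1}$ has positive curvature at a point farthest from the origin. If its first Betti number is positive, a Morse height function has a critical point of index one, and for even $n$ the curvature is negative there. On a torus in $S^3$ the integral of $K_f+1$ is zero. This proves the statements of necessity.

Let $K$ be positive somewhere on $S^n$. If $K$ is constant, take a round sphere. Otherwise apply Theorem \ref{T4} to a round sphere whose curvature lies between $\min K$ and $\max K$.

For Theorem \ref{T2}(ii), take a connected graph with straight edges in $\R^{n+1}$ with the required first Betti number. Place small round spheres at the vertices. Join them smoothly along the edges by thin necks of revolution, whose radius is a function of the axial coordinate. On the necks, $\II$ is positive definite along the parallels. Let $h$ be the axial coordinate there, and extend it smoothly in any way over the spherical parts. The resulting embedding is leafwise convex. If $K$ changes sign, a large dilation of it satisfies \eqref{range}.

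For $m=1$ and constant $u$, the embedding \eqref{graph} is leafwise convex, with $h$ the projection to $S^1$, and has curvature $-e^{(l-1)u}$. Under the assumptions of Theorem \ref{T3}, one of these constants equals $K$ or satisfies \eqref{range}. Finally, every immersion $C^1$-close to such an embedding is a reparametrization of some $X_u$.
\end{proof}

Theorem \ref{T4} leads to a Monge-Amp\`ere equation whose type changes along the arbitrary closed set $\{K=0\}$. With $\varphi$ fixed, even local solvability is delicate for such equations; see [HH] for positive results and [Kh] for counterexamples. We use the freedom in $\varphi$ twice.

First, we write the curvature of an immersion near $f_0$ as an average of rearrangements of $K$ along the level sets of $h$. This step starts from the approximation by rearrangements in [KW]. A fast corrugation, in the spirit of convex integration [Gr], then gives an approximate solution.

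Second, varying $\varphi$ adds a term $dK(\eta)$ to the linearized equation, where $\eta$ is a free vector field. Our main estimate, a Carleman inequality (see [Ho] for the method), shows that every error caused by the change of type is absorbed by this term, however $K$ vanishes. A Nash-Moser iteration [M] with an approximate inverse, as in [Z], then gives a smooth solution.

Section 2 derives the equation and proves a stability lemma. The averaging is carried out in Section 3, and the approximate solutions are built in Section 4. Section 5 proves the linear estimate, and Section 6 completes the proof of Theorem \ref{T4}.

\section{Equation and Stability}
\noindent
Local coordinates on $M$ are written $(x^1,\dots,x^{n-1},y)$. The indices $i,j,k$ refer to the variables $x$, and $A,B,C$ to all $n$ variables. Repeated indices are summed. The ambient sectional curvature is $c$.

Let $f$ be an immersion with unit normal $\nu$. For small $u$ put $f_u=\exp_f(u\nu)$ and $\cK(u)=K_{f_u}$. Let $\omega>0$ be the cosine of the angle between the normal of $f_u$ and the normal geodesics of $f$. The second fundamental form of $f_u$ is $\omega\,(u_{AB}+\Theta_{AB})$, where $\omega$ and $\Theta$ are smooth functions of $(z,u,Du)$ and $\Theta(z,0,0)=\II$. Hence
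\begin{equation}\label{MA}
\cK(u)=H(z,u,Du)\det\big(u_{AB}+\Theta_{AB}(z,u,Du)\big),\qquad H>0.
\end{equation}
The velocity of $f_{u+sv}$ at $s=0$ has normal component $\omega v$ and tangential component $v\nabla u$. The variation formula for the elementary symmetric functions $\sigma_k$ of the principal curvatures [R] gives
\begin{equation}\label{lin}
\cK'(u)v=\dv\big(T\nabla(\omega v)\big)+qv,\qquad
q=\omega(\sigma_1\sigma_n+c\,\sigma_{n-1})+\langle\nabla u,\nabla\cK(u)\rangle .
\end{equation}
Here all quantities belong to $f_u$, and $T^{AB}=\operatorname{cof}(\II)^{AB}/\det g$. This tensor is divergence free by the Codazzi equations.

Put $P=(\II_{ij})$, and suppose that $P$ is positive definite, with inverse $(P^{ij})$. The formula for the inverse of a block matrix gives
\begin{equation}\label{T}
T=\alpha\,\hat Y\otimes\hat Y+\cK(u)\,P^{ij}\partial_i\otimes\partial_j,\qquad
\alpha=\frac{\det P}{\det g},\qquad \hat Y=\partial_y-P^{ij}\II_{jy}\,\partial_i .
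\end{equation}
By continuity this also holds where $\cK(u)=0$. In particular $T$ vanishes nowhere on a leafwise convex immersion.

We shall use Moser's path argument in the following form. Let $G_0,G_1\in C^\infty(M)$ and $G_s=(1-s)G_0+sG_1$. If a smooth family of vector fields $Z_s$ satisfies
\begin{equation}\label{path}
dG_s(Z_s)=G_0-G_1,\qquad 0\le s\le1,
\end{equation}
then its flow $\sigma$ at time one satisfies $G_1\circ\sigma=G_0$. Where $dG_s\ne0$ one can take $Z_s=(G_0-G_1)\nabla G_s/|\nabla G_s|^2$.

\begin{lem}\label{generic}
In Theorem \ref{T4} we may assume that $h$ and $F=K_{f_0}$ are Morse functions with the following properties.

\noindent (i) At each critical point $p$ of $h$, $dF(p)\neq0$ and $F(p)$ is a regular value of $K$.

\noindent (ii) At each critical point of $F$, the Hessian of $F$ does not vanish identically on $\ker dh$.
\end{lem}
\begin{proof}
First perturb $h$ to a Morse function. Since $T\ne0$, the map from the $3$-jet of $u$ at a point to $(\cK(u),d\cK(u))$ at that point is a submersion near $u=0$. By Thom's transversality theorem and Sard's theorem, $\cK(u)$ is a Morse function satisfying (i) for a generic small $u$. A small change of $h$ near the critical points of $F$ then gives (ii).
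\end{proof}

\begin{lem}\label{stable}
Let $f_0$ be leafwise convex and let $F=K_{f_0}$ be a Morse function. If $\bar K$ is sufficiently $C^\infty$-close to $F$, then $\bar K=K_f$ for an immersion $f$ as $C^2$-close to $f_0$ as we wish.
\end{lem}
\begin{proof}
Let $z_1,\dots,z_d$ be the critical points of $F$. Since $T\ne0$, there are functions $w_a$ with $(\cK'(0)w_a)(z_b)=\delta_{ab}$. By the inverse function theorem, there is a small combination $u$ of the $w_a$ such that $\cK(u)$ and $\bar K$ have the same critical value near each $z_a$. After composing $\bar K$ with a diffeomorphism near the identity, they also have the same critical points.

Take $G_0=\cK(u)$ and $G_1=\bar K$. Every $G_s$ has exactly these critical points, all nondegenerate, and $G_0-G_1$ vanishes at them. Near each of them the partial derivatives of $G_s$ are local coordinates, so Hadamard's lemma solves \eqref{path} there. A partition of unity gives a global solution $Z_s$, which is small together with $G_0-G_1$. Thus $\cK(u)=\bar K\circ\sigma$ with $\sigma$ near the identity, and we take $f=(f_0)_u\circ\sigma^{-1}$.
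\end{proof}

\section{Averaging of the prescribed function}
\noindent
From now on $f_0$, $h$ and $F$ are as in Lemma \ref{generic}, and $M^*=\{dh\neq0\}$. A \emph{foliation chart} is a chart $(x,y)$ in $M^*$ in which $y$ is a lift of $h$.

\begin{prop}\label{avg}
There are an immersion $f$ arbitrarily $C^2$-close to $f_0$, a diffeomorphism $\varphi_0$, and a smooth family of diffeomorphisms $\Phi_\theta$, $\theta\in\R/\Z$, such that $\hat K=K\circ\varphi_0$ satisfies the following.

\noindent (i) $h\circ\Phi_\theta=h$, and all $\Phi_\theta$ are the identity outside a compact subset of $M^*$.

\noindent (ii) $K_f=\int_0^1\hat K\circ\Phi_\theta\,d\theta$.

\noindent (iii) For every $z\in M$ there is a $\theta$ with $d\hat K(\Phi_\theta z)\ne0$.
\end{prop}
\begin{proof}
By Lemma \ref{stable}, it suffices to obtain (i) and (iii) with $\int_0^1\hat K\circ\Phi_\theta\,d\theta$ arbitrarily $C^\infty$-close to $F$.

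\emph{Step 1: approximation in $L^1$.} By Lemma \ref{generic}(i), there are disjoint closed balls $D_p$ around the critical points of $h$ on which $dF\neq0$, and orientation preserving embeddings $\iota_p:D_p\to M$ with disjoint images such that $K\circ\iota_p=F$. Let $Z=M\setminus\bigcup\operatorname{int}D_p$. The complement of $\bigcup\iota_p(D_p)$ is connected and contains the extremal points of $K$. So by \eqref{range}, $K$ takes every value of $F$ on it.

Fill the interior of $Z$, up to a set of small measure, by finitely many disjoint closed balls on each of which $F$ is almost constant. Embed them, preserving orientation, in disjoint small balls of that complement where $K$ is near the corresponding constant. By the disc theorem [Hi, Ch.~8], these embeddings and the $\iota_p$ extend to one diffeomorphism of $M$. Composing $K$ with it gives a function $K_0$ such that
\begin{equation}\label{L1}
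K_0-F\ \text{ is supported in } Z\ \text{ and is as small as we wish in } L^1 .
\end{equation}

\emph{Step 2: smoothing.} Choose vector fields $Y_1,\dots,Y_d$ such that at each point of $Z$ one of them is nonzero, and each $Y_a$ is a compactly supported multiple of $\partial_y$ in a foliation chart. Let $x_a$ be the first coordinate of that chart, so that $Y_ax_a=0$. Choose fields $X_1,\dots,X_l$ with compact support in $M^*$ which are tangent to the level sets of $h$ and span $\ker dh$ on the supports of all $Y_a$.

Let $\beta$ be a smooth probability density supported in $(-1,1)$. For a vector field $X$ and small $\delta>0$ put $A_Xv=\int v\circ e^{\delta sX}\beta(s)\,ds$. Define
\[
\mathbb A_d=A_{X_1}\cdots A_{X_l},\qquad \mathbb A_{a-1}=\mathbb A_aA_{Y_a}\quad(1\le a\le d).
\]
Then $\mathbb A_0F\to F$ in $C^\infty$ as $\delta\to0$, and we fix a small $\delta$. The operator $\mathbb A_0$ is an integral over a composition of $l+d$ flows. As a function of the flow parameters, this composition is a submersion wherever its value is near $Z$. Hence $\|\mathbb A_0v\|_{C^j}\le C_j\|v\|_{L^1}$ for $v$ supported in $Z$. By \eqref{L1} we can fix $K_0$ with $\mathbb A_0K_0$ close to $F$.

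\emph{Step 3: replacing the transversal averages by diffeomorphisms.} Choose a smooth function $\varsigma:\R/\Z\to[-1,1]$ whose distribution is weakly close to $\beta\,ds$, and redefine $A_{Y_a}v=\int_0^1v\circ e^{\delta\varsigma(\theta)Y_a}\,d\theta$. Since $K_0$ is a fixed smooth function, $\mathbb A_0K_0$ remains close to $F$. For $\mu>0$ the map
\[
\Xi_a(z)=e^{\delta\varsigma(\mu x_a(z))Y_a}(z)
\]
is a diffeomorphism, because $Y_ax_a=0$. For smooth $v$ we have $v\circ\Xi_a=A_{Y_a}v+G(z,\mu x_a(z))$. Here $G(z,\theta)$ is smooth, is supported over $\operatorname{supp}Y_a$, and is periodic with mean zero in $\theta$.

Apply $\mathbb A_a$ to the last term, and let $s_1,\dots,s_l$ be the parameters of the flows of $X_1,\dots,X_l$. Since $\delta$ is small and the $X_b$ span $\ker dh$, the phase $x_a$ has nonzero gradient in $s$ on the support of the integrand. The density in $s$ is smooth, and $G$ has periodic $\theta$-primitives of every order. Repeated integration by parts in $s$ therefore gives
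\[
\mathbb A_a(v\circ\Xi_a)\to\mathbb A_{a-1}v\quad\text{in }C^\infty\text{ as }\mu\to\infty .
\]
Define $K_a=K_{a-1}\circ\Xi_a$ successively, each time with $\mu$ large enough, and put $\hat K=K_d$. Then $\mathbb A_d\hat K$ is close to $F$.

\emph{Step 4: the loop.} Let $\Psi_s=e^{\delta s_lX_l}\circ\cdots\circ e^{\delta s_1X_1}$ for $s\in[-1,1]^l$, so that $\mathbb A_d\hat K$ is an average of the functions $\hat K\circ\Psi_s$. Suppose that $d\hat K(\Psi_sz)=0$ for some $z$ and all $s$. Then $z$ is a critical point of $\mathbb A_d\hat K$. So it is close to a critical point of $F$, and lies in $Z$. The map $s\mapsto\Psi_sz$ is then a submersion into a level set of $h$, and $\hat K$ is constant on its image. Hence the Hessian of $\mathbb A_d\hat K$ at $z$ vanishes on $\ker dh$. For a close approximation this contradicts Lemma \ref{generic}(ii).

By compactness, there is a finite set of parameters such that every $z$ satisfies $d\hat K(\Psi_sz)\ne0$ for some $s$ in this set. Take a smooth loop $s(\theta)$ in the cube which passes through the set and whose distribution is weakly close to $\prod\beta(s_b)\,ds_b$. Then $\Phi_\theta=\Psi_{s(\theta)}$ has the required properties.
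\end{proof}

\section{Approximate solutions}
\noindent
We fix $f$, $\hat K$ and $\Phi_\theta$ from Proposition \ref{avg}. The immersion $f$ is leafwise convex with the same $h$, and $\cK(u)$ now refers to graphs over $f$. For a large integer $\lambda$ put
\[
\varphi_\lambda(z)=\Phi_{\lambda h(z)}(z),\qquad K_\lambda=\hat K\circ\varphi_\lambda .
\]
Since $\Phi_\theta$ preserves $h$, the map $\varphi_\lambda$ is a diffeomorphism, with inverse $z\mapsto\Phi_{\lambda h(z)}^{-1}(z)$. \emph{All constants below are independent of $\lambda$.}

By Proposition \ref{avg}(iii), there is an $\varepsilon>0$ such that $\max_\theta|d\hat K|(\Phi_\theta z)>5\varepsilon$ for all $z$. So there is a smooth function $\chi\ge0$ on $M\times\R/\Z$ with
\[
\int_0^1\chi(z,\theta)\,d\theta=1,\qquad \operatorname{supp}\chi\subset\{(z,\theta):|d\hat K|(\Phi_\theta z)>4\varepsilon\}.
\]
For $0<a\le4$ put
\[
\Omega(a)=\{z\in M:\ |d\hat K|(\varphi_\lambda z)<a\varepsilon\}.
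\]
The equation will be solved exactly on $\Omega(2)$. The error elsewhere will be removed by \eqref{path}.

Fix compact sets $M_1\subset\operatorname{int}M_2$, $M_2\subset M^*$, such that the family $\Phi_\theta$ is supported in $\operatorname{int}M_1$. The sets $\Omega(a)$ lie in the closure of the union of the supports of the $\Phi_\theta$. Cover $M_2$ by finitely many foliation charts, and call $(x,\lambda y)$ \emph{stretched coordinates}. Their transition maps have bounded derivatives of every order. For functions and vector fields, $|\cdot|_j$ denotes the $C^j$ norm on $M_2$ in stretched coordinates. Every function $v(z,\lambda h(z))$, with $v$ smooth on $M\times\R/\Z$, is bounded in all these norms.

\begin{prop}\label{approx}
Let $N\geq 1$. For large $\lambda$ there is a smooth function $u_0$ supported in $M_1$ such that $|u_0|_j\le C_j\lambda^{-2}$ for all $j$, the function $\cK(u_0)-K_\lambda$ is supported in $M_1$, and
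\[
|\cK(u_0)-K_\lambda|_1\le C\lambda^{-2},\qquad |\cK(u_0)-K_\lambda|\le C\lambda^{-N-1}\ \text{ on }\Omega(4).
\]
\end{prop}
\begin{proof}
We take $u_0=\sum_{j=2}^{N+2}\lambda^{-j}w_j(z,\lambda h(z))$, with $w_j(z,\theta)$ periodic and of mean zero in $\theta$. Substitution in \eqref{MA} gives
\[
\cK(u_0)=\sum_{j=0}^N\lambda^{-j}e_j(z,\lambda h(z))+O(\lambda^{-N-1})
\]
in every norm $|\cdot|_j$. The determinant is affine along the rank one direction $dh\otimes dh$, with a slope that depends only on the restriction of the matrix to $\ker dh$. Let $\alpha_0=T(dh,dh)$, computed for $f$; it is positive on $M^*$. Then
\[
e_0=K_f+\alpha_0\partial_\theta^2w_2,\qquad e_j=\alpha_0\partial_\theta^2w_{j+2}+r_j\quad(j\ge1),
\]
where $r_j$ depends only on $w_2,\dots,w_{j+1}$. By Proposition \ref{avg}(ii) we can choose $w_2$ so that $e_0=\hat K(\Phi_\theta z)$. We then choose $w_{j+2}$ successively so that $e_j=\bar r_j(z)\chi(z,\theta)$, where $\bar r_j$ is the mean of $r_j$ in $\theta$. All $w_j$ and $r_j$ vanish on the open set where the family $\Phi_\theta$ is the identity, so the division by $\alpha_0$ is legitimate.

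It remains to check that $\bar r_1=0$. Write $w=w_2$. To first order in $\lambda^{-1}$, it contributes $\lambda^{-1}w_\theta Dh$ to $Du_0$, and
\[
w_{\theta\theta}h_Ah_B+\lambda^{-1}(h_Aw_{\theta B}+h_Bw_{\theta A}+w_\theta h_{AB})
\]
to $(u_0)_{AB}$. The determinant and the cofactor matrix of $\II_{AB}+w_{\theta\theta}h_Ah_B$ are affine in $w_{\theta\theta}$, and the contraction of the cofactor matrix with $Dh$ is independent of $w_{\theta\theta}$. So $r_1$ is a linear combination of $w_{\theta A}$, $w_\theta$ and $w_\theta w_{\theta\theta}$, with coefficients independent of $\theta$. Each of these has mean zero.
\end{proof}

\section{The linear estimate}
\noindent
Put $r=n+10$. Let $\Lambda\ge1$ be a second parameter, and let $u=u_0+\lambda^{-2}U$, where $U$ is smooth, is supported in $M_2$, and satisfies
\begin{equation}\label{U}
|U|_j\le B_j\Lambda^{(j-r)_+}\qquad\text{for all }j\ge0 .
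\end{equation}
In this section constants may depend on the sequence $(B_j)$ and on an integer $S\ge2$, but not on $\lambda$, $\Lambda$ or $U$. Define
\[
\cP V=\cK'(u)(\lambda^{-2}V),\qquad \|V\|_S=\sum_{j\le S}\Lambda^{S-j}\|V\|_{H^j},
\]
where the Sobolev norms are taken in stretched coordinates.

\begin{prop}\label{solve}
Let $\lambda\ge\lambda_0$, where $\lambda_0$ does not depend on $S$, and let $\Lambda\ge\Lambda_S$. For every smooth function $e$ supported in $\Omega(3)$, there are a function $V$ and a vector field $\eta$, both supported in $M_1$, such that
\[
\cP V+d\cK(u)(\eta)=e\ \text{ on }\Omega(3),\qquad \|V\|_S+\|\eta\|_{S-2}\le C\|e\|_S .
\]
Here $d\cK(u)$ is the differential of the function $\cK(u)$ on $M$.
\end{prop}

We first put the adjoint of $\cP$ in a normal form. Define
\[
\psi(z)=\int_0^{\lambda h(z)}\big(1-\chi(z,\theta)\big)\,d\theta .
\]
This function is well defined, and is bounded in all the norms $|\cdot|_j$. Near a point of $\overline{\Omega(3)}$, on a neighborhood of fixed size in stretched coordinates, $\chi(z,\theta)$ vanishes for all $\theta$ near $\lambda h(z)$. There $\psi=\lambda y'$, where $y'=y-\lambda^{-1}b(z)+\text{const}$ and $b$ has bounded derivatives in the original chart. So $(x,y')$ is a chart with uniform bounds, whose slices converge to the level sets of $h$ as $\lambda\to\infty$.

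We use the coordinates $(x,t)$ with $t=\psi$. They are uniformly equivalent to stretched coordinates. Cover $\overline{\Omega(3)}$ by cubes $Q_a$ of a fixed small size in such coordinates, whose doubles $Q_a'$ lie in $\Omega(4)$ and have bounded overlap. Let $\chi_a\in C_c^\infty(Q_a)$ have bounded derivatives and sum to $1$ near $\overline{\Omega(3)}$.

Call a function $a$ a \emph{coefficient} if $|a|_j\le C_j\Lambda^{(j-n-6)_+}$ for all $j$. By \eqref{U}, uniformly smooth functions of the coordinates and of the derivatives of $U$ up to order four are coefficients. In the chart $(x,y')$ we have $|u|+|Du|+|u_{ij}|=O(\lambda^{-1})$. So the block $P$ in \eqref{T} is uniformly positive for $\lambda\ge\lambda_0$. Put
\[
\kappa=\lambda^{-2}\cK(u),\qquad Y=\lambda^{-1}\hat Y=\partial_t+\beta^i\partial_i .
\]
The field $Y$ and the function $\alpha$ do not depend on the chart, since $Y\psi=1$, $\II(Y,\ker d\psi)=0$ and $\alpha=\lambda^{-2}T(d\psi,d\psi)$.

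Let $\cP^*$ be the adjoint of $\cP$ for $\lambda$ times the volume form of $f_u$. By \eqref{lin}, $\cP^*w=\lambda^{-2}(\omega\dv(T\nabla w)+qw)$. By \eqref{T},
\begin{equation}\label{normal}
\cL:=(\alpha\omega)^{-1}\cP^*=Y^2+G+bY+\kappa b^i\partial_i+b_0,\qquad G=\partial_i\,\kappa a^{ij}\partial_j .
\end{equation}
Here $\kappa,\beta^i,a^{ij},b,b^i,b_0$ are coefficients, and $(a^{ij})=\alpha^{-1}P^{-1}$ is uniformly positive. The factor $\kappa$ in front of $b^i$ comes from the divergence structure, and is essential below.

Fix one pair of cubes $Q\subset Q'$ in $\R^n$. Modify the coefficients near $\partial Q'$ so that they are constant outside $Q'$, keeping $(a^{ij})$ positive. Write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\R^n)$, and let $J=(\Lambda^2-\Delta)^{1/2}$. Put $\phi=\tau e^{\gamma t}$ and $\cL_\phi=e^\phi\cL e^{-\phi}$. For real $w\in C_c^\infty(Q)$ define
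\[
E(w)=\tau\|J^{-S}w\|+\|J^{-S}Yw\|+\sum_i\|J^{-S}(\kappa\partial_iw)\|,\qquad
R(w)=\sum_A\|J^{2-S}(\kappa_Aw)\| .
\]

\begin{lem}\label{carleman}
There are constants $\gamma$, $\tau_0$ and $C$ such that, for $\tau_0\le\tau\le\Lambda$,
\[
\tau^{1/2}E(w)\le C\big(\|J^{-S}\cL_\phi w\|+R(w)\big).
\]
\end{lem}
\begin{proof}
Write $E=E(w)$, $R=R(w)$ and $v=J^{-S}w$.

\emph{Step 1: reduction to $L^2$.} Let $a$ be a coefficient, or a derivative of order at most three of one. After subtracting a constant,
\[
\int|\hat a(\zeta)|\,(1+|\zeta|)^2(1+|\zeta|/\Lambda)^{S+4}\,d\zeta\le C .
\]
With $j(\zeta)=(\Lambda^2+|\zeta|^2)^{1/2}$, the operator $J^{-S}aJ^S$ has Fourier kernel $\hat a(\zeta-\zeta')j(\zeta)^{-S}j(\zeta')^S$. Expand $j(\zeta)^{-S}$ to first order about $\zeta'$. The remainder contributes at most
\[
C|\hat a(\zeta-\zeta')|\,|\zeta-\zeta'|^2\,j(\zeta')^{-2}(1+|\zeta-\zeta'|/\Lambda)^{S+2}.
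\]
By Young's inequality,
\begin{equation}\label{conj}
J^{-S}a=\big(a+S\,a_A\partial_AJ^{-2}+R_a\big)J^{-S},\qquad \|R_aJ^2\|+\|J^2R_a\|\le C .
\end{equation}
The same argument shows that $[a,\partial_A\partial_BJ^{-2}]\partial_C$ and $[a,\partial_A\partial_B\partial_CJ^{-2}]$ are bounded on $L^2$.

Let $\vartheta$ be a cutoff equal to $1$ near $\bar Q$ and supported well inside $Q'$, and put $\tilde v=\vartheta v$. Expanding with the derivatives of $\vartheta$ on the right, where they annihilate $w$, gives
\begin{equation}\label{tail}
\|J^2(v-\tilde v)\|\le C\|v\| .
\end{equation}
We may therefore cut off the derivatives of $\phi$ outside a neighborhood of $\operatorname{supp}\vartheta$. By \eqref{conj} and \eqref{tail}, for large $\tau$ the quantity $E$ is comparable to $\tau\|v\|+\|Yv\|+\sum\|\kappa v_i\|$, and also to the same expression in $\tilde v$. Taking $a=\kappa_A$ in \eqref{conj} gives
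\begin{equation}\label{obs}
\kappa_Av=J^{-S}(\kappa_Aw)-S\kappa_{AB}\partial_BJ^{-2}v-R_{\kappa_A}v,\qquad
\|\kappa_A\nabla v\|\le C(R+\|v\|).
\end{equation}

The second order coefficients of $\cL_\phi$ are $c^{AB}=Y^AY^B+\kappa a^{AB}$, where $a^{AB}=0$ unless both indices are tangential. Its coefficients of first and zeroth order are $O(\tau)$ and $O(\tau^2)$. Since $\tau\le\Lambda$, \eqref{conj} yields
\[
J^{-S}\cL_\phi w=\cL_\phi v+S\,(\partial_Cc^{AB})\,\partial_A\partial_B\partial_CJ^{-2}v+O(\tau\|v\|).
\]
Each term of $\partial_Cc^{AB}$ contains one of the factors $Y^A$, $Y^B$, $\kappa$ or $\kappa_C$. Commute this factor with the Fourier multiplier of order zero and use \eqref{obs}. This bounds the middle term by $C(E+R)$.

Let $D=Y+\frac12\partial_i\beta^i$, where the last term is a function. The operator $D$ is skew-adjoint, and $[D,p(t)]=p'(t)$ for every function $p$. Put
\[
\cS=D^2+\phi'^2+G,\qquad \cA=-2\phi'D-\phi'' .
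\]
Then $\cS$ is symmetric, $\cA$ is skew, and $\|(\cL_\phi-\cS-\cA)\tilde v\|\le CE$. Together with \eqref{tail}, this gives
\begin{equation}\label{SA}
\|(\cS+\cA)\tilde v\|\le\|J^{-S}\cL_\phi w\|+C(E+R).
\end{equation}

\emph{Step 2: the commutator.} Since $G$ commutes with functions of $t$, integration by parts gives
\begin{equation}\label{comm}
2\langle\cS\tilde v,\cA\tilde v\rangle=4\int\phi''\big((D\tilde v)^2+\phi'^2\tilde v^2\big)-\int\phi''''\tilde v^2+2\langle\phi'[D,G]\tilde v,\tilde v\rangle .
\end{equation}
The commutator $[D,G]$ is symmetric and contains only $x$-derivatives. Up to a bounded function it equals
\[
\partial_i\big((Y\kappa)a^{ij}+\kappa\,d^{ij}\big)\partial_j,\qquad d^{ij}=Ya^{ij}-a^{kj}\partial_k\beta^i-a^{ik}\partial_k\beta^j .
\]
We estimate the two resulting terms separately. We use repeatedly that $\int a\,\tilde v\,\tilde v_j=-\frac12\int a_j\tilde v^2$.

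For the first term, integration by parts and \eqref{tail} give
\[
I_1:=-\int\phi'(Y\kappa)a^{ij}\tilde v_i\tilde v_j=\big\langle\vartheta\phi'Y^Aa^{ij}\,\partial_i\partial_j(\kappa_Av),\,v\big\rangle+O(\tau\|v\|^2).
\]
Insert the identity in \eqref{obs}. The term $J^{-S}(\kappa_Aw)$ contributes $O(\tau R\|v\|)$. Up to $O(\tau\|v\|^2)$, the rest is a sum of terms $\tau\langle a\,\partial_i\partial_j\partial_BJ^{-2}v,v\rangle$. The operator $\partial_i\partial_j\partial_BJ^{-2}$ is skew-adjoint, so each of these equals $\frac\tau2\langle[a,\partial_i\partial_j\partial_BJ^{-2}]v,v\rangle$. Hence
\begin{equation}\label{I1}
|I_1|\le C\tau\|v\|(R+\|v\|).
\end{equation}

For the second term, let $\Gamma=1-\partial_ia^{ij}\partial_j$ and $\mathcal B=-\Gamma^{-1}\partial_id^{ij}\partial_j$, both acting on each slice $\{t=\text{const}\}$. By the $H^2$ elliptic estimate and duality, the composition of $\Gamma^{-1}$ with a second order operator in $x$ is bounded on $L^2$. So $\|\mathcal B\|\le C_0$ on every slice, where $C_0$ does not depend on $\gamma$. Similarly,
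\[
[D,\mathcal B]=-\Gamma^{-1}[D,\Gamma]\mathcal B-\Gamma^{-1}[D,\partial_id^{ij}\partial_j]
\]
is bounded. We have $\partial_id^{ij}\partial_j=-\Gamma\mathcal B$ and $-\Gamma(\kappa\tilde v)=G\tilde v+\partial_i(a^{ij}\kappa_j\tilde v)-\kappa\tilde v$. By \eqref{obs} and \eqref{tail},
\begin{align*}
I_2:=-\int\phi'\kappa\,d^{ij}\tilde v_i\tilde v_j&=\langle\phi'\,\partial_id^{ij}\partial_j\tilde v,\kappa\tilde v\rangle+O(\tau\|v\|^2)\\
&=\langle\phi'\mathcal B\tilde v,G\tilde v\rangle+O\big(\tau\|v\|(R+\|v\|)\big).
\end{align*}
Substitute $G=\cS-D^2-\phi'^2$, and integrate the term with $D^2$ by parts once. This gives
\begin{equation}\label{I2}
|I_2|\le C_0\int\phi'\big((D\tilde v)^2+\phi'^2\tilde v^2\big)+\tfrac14\|\cS\tilde v\|^2+C(E^2+R^2).
\end{equation}

Now fix $\gamma=C_0+1$. We have $\phi''=\gamma\phi'$, and $\phi'$ is comparable to $\tau$ because $\psi$ is bounded. Hence \eqref{comm}--\eqref{I2} imply
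\begin{equation}\label{pos}
\|\cS\tilde v\|^2+\tau\|D\tilde v\|^2+\tau^3\|\tilde v\|^2\le C\big(\|(\cS+\cA)\tilde v\|^2+E^2+R^2\big).
\end{equation}

\emph{Step 3: tangential derivatives.} Pair $G\tilde v=(\cS-D^2-\phi'^2)\tilde v$ with $\kappa\tilde v$. The positivity of $(a^{ij})$ gives
\[
\sum_i\|\kappa\tilde v_i\|^2\le C\big(\|\cS\tilde v\|\,\|\tilde v\|+\|D\tilde v\|^2+\tau^2\|\tilde v\|^2\big).
\]
With \eqref{SA} and \eqref{pos}, we obtain $\tau E^2\le C(\|J^{-S}\cL_\phi w\|^2+E^2+R^2)$. For large $\tau$ the term $CE^2$ is absorbed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{solve}]
For an integer $s$ put $\|w\|_{(s)}^2=\sum_a\|J^s(\chi_aw)\|^2$. Multiplication by a compactly supported coefficient, and the changes of coordinates between overlapping cubes, are bounded for the norms $\|J^s\cdot\|$ uniformly in $\Lambda$. For $s\ge0$ this follows from the Leibniz and chain rules, and for $s<0$ from duality.

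The weight $\phi=\tau e^{\gamma\psi}$ is globally defined. Let $w\in C_c^\infty(\Omega(3))$ and $\tilde w=e^\phi w$, and apply Lemma \ref{carleman} to each $\chi_a\tilde w$. The commutator $[\cL_\phi,\chi_a]\tilde w$ is a combination of $Y\tilde w$, $\kappa\partial_i\tilde w$ and $\tau\tilde w$, with factors that are coefficients. All our charts share the coordinate $t$ and the field $Y$. So, writing $\tilde w=\sum_b\chi_b\tilde w$, we find
\[
\sum_a\|J^{-S}[\cL_\phi,\chi_a]\tilde w\|^2\le C\sum_bE(\chi_b\tilde w)^2 .
\]
This is absorbed when $\tau$ is large. Fix such a $\tau$ and let $\Lambda_S=\tau$. Multiplication by $e^{\pm\phi}$ is now bounded, and therefore
\begin{equation}\label{apriori}
\|w\|_{(-S)}\le C\big(\|\cP^*w\|_{(-S)}+\|w\,d\kappa\|_{(2-S)}\big),\qquad w\in C_c^\infty(\Omega(3)).
\end{equation}
The pairing of $e$ with $w$ is at most $C\|e\|_S\|w\|_{(-S)}$. By \eqref{apriori} and the Hahn-Banach theorem, it equals the integral of $V\cP^*w+w\,d\kappa(\eta)$ for some $V$ and $\eta$ supported in $\bigcup Q_a$, with $\|V\|_S+\|\eta\|_{S-2}\le C\|e\|_S$. Replacing $\eta$ by $\lambda^{-2}\eta$ completes the proof.
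\end{proof}

\section{Exact solutions}
\noindent
Patch the flat connections of the foliation charts to a connection on $M^*$. Then $y$ is affine along its geodesics. So its exponential map, written in stretched coordinates, has bounds independent of $\lambda$. For a small vector field $\xi$ supported in $M_2$, let $\sigma_\xi(z)=\exp_z\xi(z)$.

Put $N_0=6n+32$, and take $u_0$ from Proposition \ref{approx} with $N=N_0$. For $W=(U,\xi)$ define
\[
\cF(W)=\cK(u_0+\lambda^{-2}U)-K_\lambda\circ\sigma_\xi .
\]
By \eqref{MA}, in stretched coordinates $\cF(W)$ is a function of the point, the $2$-jet of $U$ and the value of $\xi$. When $|W|_2$ is small, all derivatives of this function are bounded independently of $\lambda$.

\begin{prop}\label{NM}
For large $\lambda$ there is a smooth $W$ supported in $M_2$ such that $\cF(W)=0$ on $\Omega(2)$ and $|W|_r\le C\lambda^{-2}$.
\end{prop}
\begin{proof}
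Convolution in stretched coordinates, with a fixed partition of unity and fixed cutoffs, gives smoothing operators $\Pi_\Lambda$. They take sections supported in $M_1$ to sections supported in $M_2$, and
\[
|\Pi_\Lambda W|_j\le c_j\Lambda^j|W|_0,\qquad |W-\Pi_\Lambda W|_2\le C_j\Lambda^{2-j}|W|_j\quad(j\ge2).
\]
Let $\Lambda_k=\lambda^{(3/2)^k}$ and $\Omega_k=\Omega(2+2^{-k})$. Choose cutoffs $0\le\vartheta_k\le1$ supported in $\Omega_k$ and equal to $1$ on $\Omega_{k+1}$, with $|\vartheta_k|_j\le C_j2^{kj}\le C_j\Lambda_k^j$. Starting from $W_0=0$, we construct smooth $W_k$ and nondecreasing integers $N_k\ge N_0$ such that
\begin{equation}\label{ind}
|\cF(W_k)|\le\Lambda_k^{-N_k}\ \text{ on }\Omega_k,\qquad |W_{k+1}-W_k|_j\le c_j\Lambda_{k+1}^{\,j-N_k/2}\ \text{ for all }j .
\end{equation}
For $k=0$ the first inequality follows from Proposition \ref{approx}. Since $N_0/2\ge r+2$, the second inequality at the earlier steps gives
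\begin{equation}\label{Wk}
|W_k|_j\le C_j\lambda^{-2}\Lambda_k^{(j-r)_+},\qquad |\cF(W_k)|_j\le C_j\Lambda_k^j ,
\end{equation}
with constants independent of $k$ and of the integers $N_k$.

To pass from $k$ to $k+1$, write $N=N_k$, $S=4N+n+2$ and $\Lambda=\Lambda_k^{5/4}$. Let $e=\vartheta_k\cF(W_k)$. Then $|e|_0\le\Lambda_k^{-N}$ and $|e|_S\le C_N\Lambda_k^S\le C_N\Lambda^S\Lambda_k^{-N}$. By interpolation,
\[
|e|_j\le C_N\Lambda^j\Lambda_k^{-N}\qquad(0\le j\le S).
\]
The volume of $M_2$ in stretched coordinates is $O(\lambda)$, so $\|e\|_S\le C_N\Lambda^{S+1}\Lambda_k^{-N}$. By \eqref{Wk}, $U_k$ satisfies \eqref{U} with a fixed sequence $(B_j)$. Apply Proposition \ref{solve} to $-e$. Sobolev's inequality gives
\begin{equation}\label{Veta}
|V|_j+|\eta|_j\le C_N\Lambda^{j+n+3}\Lambda_k^{-N}\qquad(0\le j\le4N).
\end{equation}

Define $\dot\xi$ pointwise by $\frac{d}{ds}\big|_{s=0}\sigma_{\xi_k+s\dot\xi}=-d\sigma_{\xi_k}(\eta)$. By \eqref{Wk}, $\dot W=(V,\dot\xi)$ also satisfies the bound \eqref{Veta}. On $\Omega_{k+1}$ we have $\cF(W_k)=e$, and hence
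\[
\cF'(W_k)\dot W=\cP V+d(K_\lambda\circ\sigma_{\xi_k})(\eta)=-e-de(\eta).
\]
Put $W_{k+1}=W_k+\Pi_{\Lambda_{k+1}}\dot W$. By Taylor's formula, on $\Omega_{k+1}$,
\[
|\cF(W_{k+1})|\le C\big(|e|_1|\eta|_0+|\dot W-\Pi_{\Lambda_{k+1}}\dot W|_2+|\Pi_{\Lambda_{k+1}}\dot W|_2^2\big)\le C_N\Lambda_k^{-2N+3n+14}.
\]
For the middle term we used \eqref{Veta} with $j=4N$, together with $(\Lambda/\Lambda_{k+1})^{4N}=\Lambda_k^{-N}$.

Since $N\ge6n+32$, there is a threshold $L(N)$, independent of $k$ and $\lambda$, with the following property. If $\Lambda_k\ge L(N)$, then Proposition \ref{solve} applies, and
\[
|\cF(W_{k+1})|\le\Lambda_{k+1}^{-N-1}\ \text{ on }\Omega_{k+1},\qquad |\dot W|_0\le\Lambda_{k+1}^{-N/2}.
\]
Take $\lambda\ge L(N_0)$. Set $N_{k+1}=N_k+1$ if $\Lambda_{k+1}\ge L(N_k+1)$, and $N_{k+1}=N_k$ otherwise. Then $\Lambda_k\ge L(N_k)$ for all $k$, so \eqref{ind} holds for all $k$. Moreover $N_k\to\infty$. Hence $W_k$ converges in $C^\infty$, and by \eqref{ind} and \eqref{Wk} the limit has the stated properties.
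\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $W=(U,\xi)$ be given by Proposition \ref{NM}, and put $u=u_0+\lambda^{-2}U$. In the original charts, $u$ and $\xi$ are $O(\lambda^{-1})$ in $C^1$. So for large $\lambda$, $f_u$ is $C^1$-close to $f$ and $\sigma_\xi$ is a diffeomorphism. Put $\varphi_1=\varphi_\lambda\circ\sigma_\xi$ and
\[
G_1=\cK(u)\circ\varphi_1^{-1}=\hat K+\cF(W)\circ\varphi_1^{-1}.
\]
By Propositions \ref{approx} and \ref{NM}, $\cF(W)$ is supported in $M_2$ and $|\cF(W)|_1\le C\lambda^{-2}$. The map $\varphi_\lambda^{-1}$ preserves $h$ and has first derivatives $O(\lambda)$. As a map from the original charts to stretched coordinates, it therefore still has first derivatives $O(\lambda)$, and the same holds for $\varphi_1^{-1}$. Hence
\begin{equation}\label{last}
\|G_1-\hat K\|_{C^1(M)}\le C\lambda^{-1}.
\end{equation}

As a map from stretched coordinates to $M$, $\varphi_\lambda$ is uniformly Lipschitz. So $\varphi_1(z)$ and $\varphi_\lambda(z)$ are at distance $O(\lambda^{-2})$. If $|d\hat K|(\varphi_1z)\le\varepsilon$, it follows that $z\in\Omega(2)$, where $\cF(W)=0$. Thus $G_1-\hat K$ is supported in $\{|d\hat K|\ge\varepsilon\}$.

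Take $G_0=\hat K$. By \eqref{last}, for large $\lambda$ none of the functions $G_s$ has a critical point on this set. So \eqref{path} can be solved, and $G_1\circ\sigma=\hat K$ for a diffeomorphism $\sigma$. Therefore
\[
K_{f_u}=K\circ\varphi_0\circ\sigma^{-1}\circ\varphi_1 .
\]
Since $f$ can be taken arbitrarily close to $f_0$, this proves Theorem \ref{T4}.
\end{proof}

\begin{thebibliography}{HH}
\bibitem[CY]{CY} S.Y. Cheng and S.T. Yau, On the regularity of the solution of the $n$-dimensional Minkowski problem, Comm. Pure Appl. Math. 29 (1976), 495--516.
\bibitem[D]{D} B.E.J. Dahlberg, The converse of the four vertex theorem, Proc. Amer. Math. Soc. 133 (2005), 2131--2135.
\bibitem[G]{G} H. Gluck, The generalized Minkowski problem in differential geometry in the large, Ann. of Math. 96 (1972), 245--276.
\bibitem[Gr]{Gr} M. Gromov, Partial Differential Relations, Springer, 1986.
\bibitem[HH]{HH} Q. Han and J.X. Hong, Isometric Embedding of Riemannian Manifolds in Euclidean Spaces, Amer. Math. Soc., 2006.
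\bibitem[Hi]{Hi} M.W. Hirsch, Differential Topology, Springer, 1976.
\bibitem[Ho]{Ho} L. H\"ormander, The Analysis of Linear Partial Differential Operators IV, Springer, 1985.
\bibitem[KW]{KW} J.L. Kazdan and F.W. Warner, Existence and conformal deformation of metrics with prescribed Gaussian and scalar curvatures, Ann. of Math. 101 (1975), 317--331.
\bibitem[Kh]{Kh} M. Khuri, Counterexamples to the local solvability of Monge-Amp\`ere equations in the plane, Comm. Partial Differential Equations 32 (2007), 665--674.
\bibitem[M]{M} J. Moser, A rapidly convergent iteration method and non-linear partial differential equations I, Ann. Scuola Norm. Sup. Pisa 20 (1966), 265--315.
\bibitem[O]{O} V.I. Oliker, Hypersurfaces in $\R^{n+1}$ with prescribed Gaussian curvature and related equations of Monge-Amp\`ere type, Comm. Partial Differential Equations 9 (1984), 807--838.
\bibitem[R]{R} R.C. Reilly, Variational properties of functions of the mean curvatures for hypersurfaces in space forms, J. Differential Geom. 8 (1973), 465--477.
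\bibitem[W]{W} Z. Wang, A prescribed Gauss-Kronecker curvature problem on the product of unit spheres, arXiv:0904.0503.
\bibitem[Z]{Z} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems I, Comm. Pure Appl. Math. 28 (1975), 91--140.
\end{thebibliography}
\end{document}
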